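# Pushing unitaries into small corners: pure C\*-algebras are K-stable

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every pure C\*-algebra is K-stable, answering a question of Thiel. We also show that unital pure C\*-algebras have exponential rank at most $2+\varepsilon$, and at most $1+\varepsilon$ when simple. In contrast, we construct a simple unital AH algebra of infinite exponential rank.

## 1. Introduction

Write $U(A)$ for the group of unitaries in $1+A$, and $U_0(A)$ for its identity component. Following Thomsen [Th], $A$ is *K-stable* if all inclusions $U(M_n(A))\to U(M_{n+1}(A))$ are weak homotopy equivalences. Following Winter [W], $A$ is *pure* if its Cuntz semigroup is almost unperforated and almost divisible. Pure algebras include all $\mathcal Z$-stable algebras, all purely infinite algebras in the sense of [KR], and the reduced C\*-algebras of nonabelian free groups. Thiel asked whether every pure C\*-algebra is K-stable [STW, Problem LVIII].

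**Previous results on K-stability.** Jiang [J] proved K-stability for $\mathcal Z$-stable algebras. Zhang proved it for simple purely infinite algebras, and Lin's stable rank one theorem gives the statement on $\pi_0$ for simple pure algebras; see the account in [EHSSTW]. The best result I know is due to Evington, Hua, Schafhauser, Seth, Tikuisis and White [EHSSTW]. They treat unital algebras with strict comparison by bounded traces and almost divisible unit, and unital simple pure algebras whose quasitraces are traces. Neither simplicity [To] nor proper infiniteness [PI] implies K-stability.

**Theorem A.** *Every pure C\*-algebra is K-stable. Hence $\pi_k(U(A))\cong K_{k+1}(A)$ for all $k\ge0$.*

No unit, simplicity or hypothesis on traces is needed. In particular, the theorem covers all nonsimple purely infinite algebras. It also allows quasitraces that are not traces, which exist by [OA].

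**Previous results on exponential rank.** For unital $A$, write $\operatorname{cer}(A)\le n+\varepsilon$ if products of $n$ exponentials $e^{ih}$, $h=h^*$, are dense in $U_0(A)$. The bound $1+\varepsilon$ is known for, among others:

- algebras of real rank zero [L1];
- simple AH algebras of bounded dimension [P1];
- separable simple $\mathcal Z$-stable algebras of rational tracial rank at most one [L2];
- a class of monotracial reduced free products [ELN].

Phillips [P2] found nonsimple algebras of arbitrarily large exponential rank. I know of no earlier simple example of rank greater than $1+\varepsilon$.

**Theorem B.** *If $A$ is unital and pure, then $\operatorname{cer}(A)\le2+\varepsilon$. If $A$ is also simple, then $\operatorname{cer}(A)\le1+\varepsilon$. The second bound fails for some nonsimple $\mathcal Z$-stable algebra.*

**Theorem C.** *There is a simple separable unital AH algebra $A$ with a unique tracial state such that $\operatorname{cer}(M_n(A))=\infty$ for all $n$.*

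**Method.** In their work on the corona of $\mathcal Z\otimes\mathcal K$, Lin and Ng [LN, §§4–5] use Cuntz comparison to deform a unitary into a small corner. They then correct its determinant in that corner, so that what remains has bounded length. We carry out the first step for continuous families in any pure algebra, which gives Theorem A. Adding the second step gives Theorem B. Theorem C, proved separately, shows that pureness cannot be omitted from Theorem B.

## 2. Conventions

We identify $A$ with the upper left corner of $M_N(A)$, and $U(A)$ with $U(A)\oplus1$. For $a\ge0$, write $[a]$ for its Cuntz class, $\operatorname{her}(a)=\overline{aAa}$, and $\operatorname{ran}a$ for its closed range in the universal representation. Pureness means:

- **(AU)** If $px\le qy$ with integers $p>q\ge1$, then $x\le y$.
- **(AD)** For $a\in(A\otimes\mathcal K)_+$, $\epsilon>0$ and $n\ge1$, there is $y$ with $ny\le[a]$ and $[(a-\epsilon)_+]\le(n+1)y$.

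It passes to matrix algebras and quotients. We use the basic rules of Cuntz comparison [KR, §2] and the following standard facts.

**(F1)** If $\|a-b\|<\epsilon$ and $t\ge0$, then $[(a-t-\epsilon)_+]\le[(b-t)_+]$. If $[a]\le[b]$ and $\epsilon>0$, there are $\gamma>0$ and $y$ with $y^*y=(a-\epsilon)_+$ and $yy^*\in\operatorname{her}((b-\gamma)_+)$.

**(F2)** The map $|y|z|y|\mapsto yzy^*$ extends to an isomorphism $\operatorname{her}(y^*y)\to\operatorname{her}(yy^*)$ preserving Cuntz classes.

**(F3)** If $b$ is bounded below on $\operatorname{ran}a$, then $[a]\le[b^*b]$.

**(F4)** Suppose $\|W\xi\|\le\alpha\|\xi\|$ on one subspace and $\|W\zeta\|\ge\beta\|\zeta\|$ on another, with $\alpha<\beta$. Then $\|\xi+\zeta\|^2\ge\gamma(\|\xi\|^2+\|\zeta\|^2)$, where $\gamma>0$ depends only on $\alpha$, $\beta$ and a bound for $\|W\|$.

**Lemma 2.1.** *Let $A$ be pure, $a\in A_+$, $\epsilon>0$ and $n\ge2$. There are a subalgebra $M_n(B)\subset\operatorname{her}(a)$ and $k,c\in B_+$, with $\|k\|\le1$ and $kc=c$, such that $k_i=k\otimes e_{ii}$ and $c_i=c\otimes e_{ii}$ satisfy*
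$$n[k_1]\le[a],\qquad[(a-\epsilon)_+]\le(n+1)[c_1].$$
*The element $k_1$ is not invertible in any representation of $M_n(B)$ on a nonzero space.*

*Proof.* By (AD) and (F1), choose $b$ and $\gamma$ with $n[b]\le[a]$ and $[(a-\epsilon)_+]\le(n+1)[(b-2\gamma)_+]$. Put $B=\operatorname{her}((b-\gamma)_+)$, and embed $M_n(B)$ by (F1) and (F2). Take $k=\min((b-\gamma)_+/\gamma,1)$ and $c=(b-2\gamma)_+$. A representation that makes $k_1$ invertible kills $k_2$, and hence kills $k_1$. ∎

## 3. Thinning the spectrum near $-1$

For a unitary $u$ and $0<\eta<1$, put
$$\kappa_\eta(u)=(\eta-|u+1|)_+ .$$
By functional calculus, $u$ is homotopic to a unitary in $1+\operatorname{her}(\kappa_\eta(u))$. We show that a small perturbation makes this corner small.

**Lemma 3.1.** *Let $A$ be pure and $X$ a compact metric space of dimension $m<\infty$. Let $u\in U(C(X,A))$, $0<\eta<1$ and $R\in\mathbb N$. There are $u'\in U(C(X,A))$ and $\eta'\in(0,\eta)$ such that*
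$$\|u'-u\|\le3\eta,\qquad u'-u\in\operatorname{her}(\kappa_\eta(u)),$$
$$R[\kappa_{\eta'}(u'(x))]\le[\kappa_\eta(u(x))]\quad(x\in X).$$

*Proof.* Put $a=\kappa_\eta(u)$, $n=2m+3$, $C=n+1$ and $\epsilon=\eta/10$.

*Step 1.* We find $k,c\in\operatorname{her}(a)_+$ with $\|k\|\le1$ and $kc=c$ such that, for all $x$,
$$2[k(x)]\le[a(x)],\qquad[(a(x)-\eta/2)_+]\le C[c(x)].\tag{1}$$

Take a finite partition of unity $(\varphi_i)$, with at most $m+1$ members nonzero at any point, and points $x_i$ with $\|a(x)-a(x_i)\|<\epsilon/2$ wherever $\varphi_i(x)\ne0$. By Lemma 2.1, choose $b_i\in\operatorname{her}((a(x_i)-\epsilon)_+)_+$ with
$$n[b_i]\le[(a(x_i)-\epsilon)_+],\qquad[(a(x_i)-2\epsilon)_+]\le C[b_i].$$
Put $b=\sum_i\varphi_i\,a^{1/2}b_ia^{1/2}$. Where $\varphi_i(x)\ne0$ we have $b_i^{1/2}a(x)b_i^{1/2}\ge\frac\epsilon2b_i$, so the $i$th summand has class $[b_i]$. Therefore
$$n[b(x)]\le(m+1)[a(x)],\qquad[(a(x)-3\epsilon)_+]\le C[b(x)].$$
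By (AU), $2[b(x)]\le[a(x)]$.

For each $x$, there is $\gamma_x>0$ with $[(a(x)-4\epsilon)_+]\le C[(b(x)-2\gamma_x)_+]$. By (F1) and compactness, a single $\gamma>0$ satisfies $[(a(x)-5\epsilon)_+]\le C[(b(x)-\gamma)_+]$ for all $x$. Take $k=\min(b/\gamma,1)$ and $c=(b-\gamma)_+$.

*Step 2.* Choose $\theta\in(0,\pi)$ with $|e^{i\theta}-1|=2\eta$, and put
$$u'=ue^{i\theta k},\qquad a'=\kappa_{\eta/4}(u').$$
Then $\|u'-u\|\le2\eta$ and $u'-u\in\operatorname{her}(a)$. The support projection of $a$ commutes with $u'$. On its complement, $u'=u$ and $|u+1|\ge\eta$. Hence $a'\in\operatorname{her}(a)$.

Fix $x$ and suppress it from the notation. For a unit vector $\xi\in\operatorname{ran}a'$,
$$\tfrac\eta2\le\|(u+1)\xi\|+\|(a-\tfrac\eta2)_+\xi\|\le\tfrac\eta4+\theta\|k\xi\|+\|(a-\tfrac\eta2)_+\xi\|.$$
By (F3) and (1),
$$[a']\le[k]+C[c].\tag2$$

For $\zeta\in\operatorname{ran}c$ we have $u'\zeta=e^{i\theta}u\zeta$, so $\|(u'+1)\zeta\|\ge\eta\|\zeta\|$. By (F4), the row $Y=(a',c)$ satisfies $Y^*Y\ge\gamma'(a'^2\oplus c^2)$ for some $\gamma'>0$. Since $YY^*\in\operatorname{her}(a)$,
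$$[a']+[c]\le[a].\tag3$$
Combining (1)–(3) gives
$$(2C+2)[a']\le2[k]+2C([c]+[a'])\le(2C+1)[a].$$

*Step 3.* Iterate with $\eta/4,\eta/16,\dots$. The constant $C$ stays the same, the hereditary subalgebras decrease, and the total perturbation is less than $3\eta$. Stop after $j$ steps, where $(2C+2)^j>R(2C+1)^j$, and apply (AU). ∎

## 4. Proof of Theorem A

A small Cuntz class need not leave any room beside it: in a purely infinite quotient, its support can be everything. The next lemma creates room.

Let $A$ be pure. Fix $e_0\in A_+$ and $\epsilon>0$, and put $e=(e_0-\epsilon)_+$. The set
$$\Sigma=\{\pi\in\widehat A:\|\pi(e_0)\|\ge\epsilon\}$$
is quasi-compact. Call $b\in A_+$ *large* if $\pi(b)\ne0$ for all $\pi\in\Sigma$. We need three observations.

**(L1)** If $b$ is large, so is $(b-\gamma)_+$ for small $\gamma$, by compactness. Thus Lemma 2.1 can be applied to $b$ with all $c_i$ large.

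**(L2)** If $b$ is large, then $e_0$ has norm less than $\epsilon$ modulo the closed ideal generated by $b$. Hence $[(e_0-\epsilon')_+]\le K[b]$ for some $\epsilon'<\epsilon$ and $K\in\mathbb N$.

**(L3)** If $b,b'$ are large, there is a large $z$ with $[z]\le[b],[b']$. Indeed, take common $\epsilon'$ and $K$ in (L2), choose a large $z$ with $(K+1)[z]\le[(e_0-\epsilon')_+]$, and apply (AU).

**Lemma 4.1.** *Let $F\subset\mathbb C1+\operatorname{her}(e)$ be a compact set of contractions. There are a large $c$ and $h=h^*\in A$, with $\|h\|\le\pi/2$, such that*
$$|\langle e^{ih}y\zeta,\zeta\rangle|\le\tfrac14\|\zeta\|^2\qquad(y\in F,\ \zeta\in\operatorname{ran}c).$$

*Proof.* Put $\delta=1/20$. Passing to a $\delta$-net, it suffices to obtain the bound $3\delta$ when $F$ is finite and contains $1$. Let $L=|F|$.

*Step 1: a properly infinite quotient.* Apply Lemma 2.1 to $e_0$ with $n=2L$, and write $k'=k_1$ and $c'=c_1$, with $c'$ large. Put $q=\sum_{y\in F}y^*k'^2y$. Let $I$ be the closed ideal generated by $(\delta^2-q)_+A(\delta^2-q)_+$, and let $Q=A/I$. Bars denote images in $Q$. If $Q=0$, go to Step 3 with $p=0$.

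We have $\bar q\ge\delta^2$ in every nondegenerate representation of $Q$. So $Q$ is unital, and
$$2[1]\le2L[\bar k']\le[1].$$
If $b\in Q_+$ is full, then $[1]\le K[b]$ for some $K$. Hence $2(K+1)[1]\le K[b]$, and (AU) gives $2[1]\le[b]$. Thus $\operatorname{her}(b)$ contains the range projections of two isometries with orthogonal ranges.

The element $\bar c'$ is full. Indeed, an irreducible representation of $Q$ that kills $\bar c'$ lies outside $\Sigma$, so it kills $\bar e$ and maps $F$ to scalars. It then makes $\bar k'$ invertible, contrary to Lemma 2.1.

*Step 2: squeezing in $Q$.* We claim that for $y\in Q$ and $\beta>0$ there are isometries $w,w'\in Q$ with $\|w'^*yw\|\le2\beta$. This is a form of Kirchberg's squeezing property [K].

Apply Lemma 2.1 to $(\beta-|y|)_+$ with $n=2$ and tolerance $\beta/2$, and put $y'=y+2\beta k_1$. Suppose an irreducible representation $\pi$ kills $y'$. On $\operatorname{ran}\pi(c_1)$, the operator $\pi(y)$ equals $-2\beta$ and has norm at most $\beta$. Hence $\pi(c_1)=0$, which forces $|\pi(y)|\ge\beta/2$. Then $\pi(k_1)$ is invertible, a contradiction. So $y'$ is full.

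Choose $\gamma>0$ with $(|y'|-\gamma)_+$ full. Take isometries $w,w_2$ with orthogonal range projections in its hereditary subalgebra. Put $g=\max(|y'|,\gamma)^{-2}$ and $t=y'gw_2$. Then $t^*y'w=w_2^*w=0$, and $t^*t=w_2^*gw_2$ is invertible. The isometry $w'=t(t^*t)^{-1/2}$ proves the claim.

Start with $v=1$ and an isometry $v'$ with $v'v'^*\in\operatorname{her}(\bar c')$. For each $y\in F$ in turn, apply the claim to $v'^*\bar yv$ and replace $(v,v')$ by $(vw,v'w')$. Earlier estimates persist. We obtain a full projection $p=v'v'^*\in\operatorname{her}(\bar c')$ with
$$\|p\bar yv\|<\delta/L\qquad(y\in F).\tag4$$

*Step 3: lifting.* Lift $p$ to $b\in\operatorname{her}(c')_+$. Every $\pi\in\Sigma$ is nonzero on $b$ or on $c'Ic'$. By compactness, we can make $b$ large by adding a positive element of $c'Ic'$. Choose $0<\gamma<1$ with $c''=(b-\gamma)_+$ large, and put
$$k''=\min(b/\gamma,1),\qquad q'=\sum_{y\in F}y^*k''^2y.$$
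Then $\bar k''=p$. Also $k'k''=k''$, so $q'\le q$.

The element $g'=(\delta^2-q')_+$ is nonzero in every irreducible representation $\pi$ of $A$. This follows from $q'\le q$ if $\pi(I)\ne0$, and from (4) otherwise. By compactness, there is a large $a\in g'Ag'$. It satisfies
$$\|k''y\xi\|\le\delta\|\xi\|\qquad(y\in F,\ \xi\in\operatorname{ran}a).$$
Since $1\in F$, the element $a'=(1-k'')a(1-k'')$ is large. It is orthogonal to $c''$, and
$$\|k''y\zeta\|\le\tfrac{2\delta}{1-\delta}\|\zeta\|\le3\delta\|\zeta\|\qquad(y\in F,\ \zeta\in\operatorname{ran}a').\tag5$$

*Step 4: a quarter turn.* By (L1), (L3) and (F1), there are $y_1,y_2$ with $y_1^*y_1=y_2^*y_2$ large, $y_1y_1^*\in\operatorname{her}(a')$ and $y_2y_2^*\in\operatorname{her}(c'')$. Put $z=y_1y_2^*$. For small $\gamma$, the element $c=(zz^*-\gamma)_+$ is large.

The contraction $w=\max(zz^*,\gamma)^{-1/2}z$ satisfies $w^2=0$, $ww^*c=c$ and $k''w^*=w^*$. Define $h$ by $ih=\frac\pi2(w-w^*)$. For $\zeta\in\operatorname{ran}c$ we have $e^{-ih}\zeta=w^*\zeta$, so
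$$\langle e^{ih}y\zeta,\zeta\rangle=\langle k''y\zeta,w^*\zeta\rangle.$$
Now apply (5). ∎

**Proof of Theorem A.** Let $X$ be a closed disc of dimension $m\ge0$, and let $u:X\to U(M_N(A))$ be continuous with $u(\partial X)\subset U(A)$. We deform $u$ into $U(A)$, keeping the boundary in $U(A)$ throughout. This shows that $U(A)\to U(M_N(A))$ is a weak homotopy equivalence for every $N$, which suffices. Nearby unitaries are joined by taking polar parts along the straight line; this respects the boundary condition.

*First deformation.* Choose $e_0$ from an approximate unit and $\epsilon$ small. With $e=(e_0-\epsilon)_+$ acting diagonally, replace $u$ by the polar part of $1+e(u-1)e$. Now $u(x)-1\in M_N(\operatorname{her}(e))$.

*Second deformation.* Apply Lemma 4.1 to the entries $u_{11}(x)$. Put $s=e^{ih}\oplus1$, and deform $u$ to $u_1=su$ along $e^{ith}$. Then $u_1(x)+1$ is bounded below by $3/4$ on $\operatorname{ran}c$.

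Let $\eta=1/20$. Since $s+1$ is bounded below by $\sqrt2$, the operator $u_1(x)-s=s(u(x)-1)$ is bounded below on $\operatorname{ran}\kappa_\eta(u_1(x))$. By (F3),
$$[\kappa_\eta(u_1(x))]\le N[e].$$

*Third deformation.* By (L1) and (L2), choose orthogonal large $c_0,\dots,c_m\in\operatorname{her}(c)$ and $K$ with $N[e]\le K[c_j]$ for all $j$. Lemma 3.1 with $R=K+1$, followed by (AU), gives a nearby unitary $u_2$ and $a=\kappa_{\eta'}(u_2)$ with
$$[a(x)]\le[c_j]\qquad(x\in X,\ 0\le j\le m).\tag6$$
The boundary condition persists because $u_2-u_1\in\operatorname{her}(\kappa_\eta(u_1))$.

The operator $u_2(x)+1$ is bounded below by $1/2$ on $\operatorname{ran}c$, and has norm at most $1/20$ on $\operatorname{ran}a(x)$. So (F4) applies to these two subspaces, uniformly in $x$.

*Fourth deformation.* Put $a_1=(a-\eta'/2)_+$. Choose $f:\mathbb T\to\mathbb T$, homotopic to the identity relative to $1$, with $f(z)=1$ for $|z+1|\ge\eta'/2$. Deform $u_2$ to $u_3=f(u_2)\in1+\operatorname{her}(a_1)$.

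*Last deformation.* Put $g=\min(2a/\eta',1)$, so that $ga_1=a_1$. By (6), each point of $X$ has a neighbourhood with the following property: for each $j$ there is a constant $z\in M_N(A)$ with $zz^*\in\operatorname{her}(c_j)$ and $\|z^*z-g(x)\|<1/2$ throughout the neighbourhood.

Refine this cover to a finite open cover with colours $0,\dots,m$, in which sets of the same colour are disjoint. For the $i$th set, take the element $z_i$ belonging to its colour. Take subordinate functions $\varphi_i\ge0$ with $\sum\varphi_i^2=1$, and put $Z=\sum\varphi_iz_i$. The cross terms in $Z^*Z$ vanish, so $\|Z^*Z-g\|\le1/2$. Hence $a_1Z^*Za_1\ge a_1^2/2$.

Define $Y\in C([0,1]\times X,M_N(A))$ by
$$Y(t,x)=(1-t)a_1(x)+tZ(x)a_1(x).$$
The two summands have ranges in $\operatorname{ran}a(x)$ and $\operatorname{ran}c$. By (F4), $Y^*Y\ge\gamma a_1^2$ for some $\gamma>0$. Thus $u_3-1$, regarded as constant in $t$, lies in $\operatorname{her}(Y^*Y)$.

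Let $\Theta:\operatorname{her}(Y^*Y)\to\operatorname{her}(YY^*)$ be the isomorphism (F2). Then $1+\Theta(u_3-1)$ is a homotopy of unitaries. It starts at $u_3$, because $Y(0,x)\ge0$. If $t=1$ or $x\in\partial X$, then $Y(t,x)Y(t,x)^*$ lies in the corner $A$, so the homotopy takes its value in $U(A)$. ∎

## 5. Proof of Theorem B

Let $A$ be unital and pure. For a positive matrix $a$ over $A$, put
$$\rho(a)=\inf\{p/q:q[a]\le p[1]\}.$$
This is monotone and subadditive. By (AU), a given full positive element dominates every $a$ with $\rho(a)$ small enough.

If $[a]+z\le[b]+z$ with $z\le N[1]$, then $j[a]\le j[b]+N[1]$ for all $j$. Hence $\rho(a)\le\rho(b)$.

Fix an arc $J=\{z\in\mathbb T:|z+1|<\eta\}$ with $\eta<1$. Let $\sigma:\bar J\to[0,1]$ be its counterclockwise parametrization by normalized arc length. Let $g$ be $0$ on $(-\infty,1/4]$, $1$ on $[3/4,\infty)$, and affine in between. Put $f=e^{2\pi i\,g\circ\sigma}$ on $J$ and $f=1$ elsewhere.

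**Lemma 5.1.** *Let $u\in U_0(A)$ and $a=\kappa_\eta(u)$, with $\rho(a)<\delta$. There are $N$, an element $d\in M_N(A)$ with $d\ge a$ and $\rho(d)<2\delta$, and $H=H^*\in\operatorname{her}(d)$, such that $f(u)\oplus1$ and $e^{iH}$ are joined in $U(\operatorname{her}(d))$ by a path of length at most $2\pi$.*

*Proof.* We first find a logarithm in a large matrix algebra, using a version of Thouless's charge pump. Define a loop $T(z)$ of self-adjoint tridiagonal matrices indexed by $0,1,2,\dots$ as follows.

- On $\bar J$, put $T(z)=\operatorname{diag}(\sigma(z),1,0,1,0,\dots)$.
- From the end of $J$ to $z=1$, rotate the coordinate pairs $(1,2),(3,4),\dots$, reaching $\operatorname{diag}(1,0,1,0,\dots)$.
- From $1$ to the start of $J$, rotate the pairs $(0,1),(2,3),\dots$, reaching $\operatorname{diag}(0,1,0,1,\dots)$.

Only finitely many distinct functions occur as entries. Also $T-T^2=(\sigma-\sigma^2)e_{00}$, extended by zero off $J$.

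Choose unitaries $u=u_0,u_1,\dots$ with small successive distances and $u_i=1$ for $i\ge N-1$. The matrix $(T_{ij}(u_{\min(i,j)}))$ has its first $N\times N$ block $S$ as a direct summand. Since $S-S^2$ has only five diagonals, a fine enough subdivision gives
$$\|S-S^2-(\sigma-\sigma^2)(u)e_{00}\|<1/20.$$
In the bidual, $r=1_J(u)e_{00}$ reduces $S$, and $Sr=\sigma(u)r$. On $1-r$, the spectrum of $S$ misses $[1/10,9/10]$. Thus $\varphi(S)=(\varphi\circ\sigma)(u)e_{00}$ for every continuous $\varphi$ supported in that interval. For $h=g(S)$, this gives
$$e^{2\pi ih}=f(u)\oplus1,\qquad[h]\le[(S-4/5)_+]+[a].$$

Next we move the determinant into a small corner, as in [LN]. Apply Lemma 2.1 to $(S-3/4)_+$ with tolerance $1/20$ and $n$ large. Put $K=\sum k_i$. The element $h$ acts as the unit on $M_n(B)$, so $h-K$ is positive and orthogonal to every $c_i$. Hence
$$[h-K]+n[c_1]\le[h]\le(n+1)[c_1]+[a].$$
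It follows that $\rho(h-K)\le\rho(a)+N/n$. Put
$$d=(h-K)+k_1+a,\qquad H=2\pi(h-K+nk_1).$$
Then $\rho(d)\le2\rho(a)+2N/n<2\delta$ for large $n$. With $w=e^{2\pi ik}$,
$$e^{-iH}e^{2\pi ih}=\operatorname{diag}(w^{1-n},w,\dots,w)\in1+M_n(C^*(w-1)).$$
The algebra $M_n(C^*(w-1))$ lies in $\operatorname{her}(K-K^2)$. This is contained in $\operatorname{her}(d)$, because $K-K^2\le h-K$.

Finally we use Elliott's factorization into two block diagonal unitaries (see [LN, §4]). With $p_j=w^{j-n}$, the last diagonal matrix equals
$$\operatorname{diag}(p_1,p_1^*,p_3,p_3^*,\dots)\cdot\operatorname{diag}(1,p_2,p_2^*,\dots).$$
Any unpaired final entry is $p_n=1$. A block $y\oplus y^*$ is joined to $1$ by $(y\oplus1)R_t(y^*\oplus1)R_t^*$, where $R_t$ is rotation through $t\in[0,\pi/2]$. This path has length at most $\pi$ and lies in $1+M_2(C^*(y-1))$. ∎

For $m\ge2$, put $\theta_j=-\pi+(2j-1)\pi/m$ and $\omega_j=e^{i\theta_j}$ for $1\le j\le m$.

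**Proposition 5.2.** *Let $u\in U_0(A)$. Suppose there are full $e_j\in A_+$ with $ue_j=\omega_je_j$ for $1\le j\le m$. Then $\operatorname{dist}(u,\exp(iA_{\rm sa}))\le3\pi/m$.*

*Proof.* We use weighted shifts, in the manner of Berg's technique. Let $\Omega=\operatorname{diag}(\omega_j)$, let $\xi=m^{-1/2}(1,\dots,1)$, and let $P$ be the projection onto $\mathbb C\xi$. For $w\in U(D)$, with $D$ any C\*-algebra, put $\Omega_w=\Omega(1+(w-1)P)$.

In the orthonormal basis $(\Omega^l\xi)_{0\le l<m}$, the matrix $\Omega$ is a cyclic shift with scalar weights. Conjugating by a diagonal unitary in this basis shows that
$$\Omega\operatorname{diag}(w_0,\dots,w_{m-1})\ \text{ is conjugate under }U(M_m(D))\text{ to }\ \Omega_{w_0w_{m-1}\cdots w_1}.\tag7$$

Apply Lemma 3.1 with $X$ a point and $\eta$ arbitrarily small. The perturbation preserves the relations $ue_j=\omega_je_j$. So, after shrinking $J$, we may assume that $\bar J$ contains no $\omega_j$ and that Lemma 5.1 supplies $d,H$ with $2[d]\le[e_j]$ for all $j$. Put $D=\operatorname{her}(d)$ and $v=f(u)\oplus1$.

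Self-adjoint elements lift, so it suffices to approximate $u$ in $A_\infty=\ell^\infty(A)/c_0(A)$. By (F1), there are rows $x_\alpha\in M_{1,N}(A_\infty)$, indexed by $\alpha=(j,s)$ with $s=1,2$, such that
$$x_\alpha^*x_\beta=\delta_{\alpha\beta}d,\qquad ux_{j,s}=\omega_jx_{j,s}.$$
Let $V_\alpha$ be their polar parts in the bidual, and let $V_0=(1_J(u),0,\dots,0)$. These have orthogonal ranges. We obtain homomorphisms
$$\Phi:M_{2m}(D)\to A_\infty,\qquad\Phi(y)=\sum V_\alpha y_{\alpha\beta}V_\beta^*,$$
$$\Psi:M_{m+1}(C_0(J))\to A_\infty,\qquad\Psi(F)=\sum V_\alpha F_{\alpha\beta}(u)V_\beta^*,$$
where the second sum uses the indices $0$ and $(j,1)$. Multiplication by $u$ corresponds to multiplication by $\Omega\oplus\Omega$ under $\Phi$, and by $z\oplus\Omega$ under $\Psi$.

Consider $G(z)=z\oplus\Omega_{\overline{f(z)}}$ on $\bar J$. By (7), the second block has eigenvalues $\omega_je^{-2\pi ig(\sigma(z))/m}$. So $-1$ is an eigenvalue of $G(z)$ only at $z=-1$, and the principal argument of $G$ is continuous elsewhere.

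The one-sided limits of this argument at $-1$ differ only on the two-dimensional $(-1)$-eigenspace. There they are $\operatorname{diag}(\pi,-\pi)$ and $\operatorname{diag}(-\pi,\pi)$. Rotating one into the other does not change the exponential. Hence, for any $\beta>0$, there is a continuous self-adjoint $\ell$ on $\bar J$ with $\|e^{i\ell}-G\|<\beta$ that equals the principal argument at the endpoints.

Let $\ell_0\in C(\mathbb T,\mathbb R)$ equal the principal argument off $J$. Define
$$b_1=\ell_0(u)+\Psi\big(\ell-(\ell_0\oplus\operatorname{diag}(\theta_j))\big),\qquad b_2=\Phi\big(0\oplus(H/m)1_m\big).$$
These self-adjoint elements commute, and $e^{ib_1}=u+\Psi(e^{i\ell}-(z\oplus\Omega))$. Thus $e^{i(b_1+b_2)}$ is within $\beta$ of
$$u+\Phi(W-(\Omega\oplus\Omega)),\qquad W=\Omega_{v^*}\oplus e^{iH/m}\Omega.$$

By (7), $W$ is conjugate to $\Omega_w$, where $w=v^*\oplus e^{iH}\in U(M_2(D))$. There is a path from $w$ through $v^*\oplus v$ to $1$ of length at most $3\pi$. So $w$ is a product of $m$ unitaries, each within $3\pi/m$ of $1$.

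By (7) again, some $V\in U(M_{2m}(D))$ satisfies $\|VWV^*-(\Omega\oplus\Omega)\|\le3\pi/m$. Conjugating $e^{i(b_1+b_2)}$ by $1+\Phi(V-1)$ gives an exponential within $3\pi/m+\beta$ of $u$. ∎

**The simple case.** Let $u\in U_0(A)$. If its spectrum is not $\mathbb T$, it is an exponential. Otherwise, replace it by $\varphi(u)$, where $\varphi$ is close to the identity and equals $\omega_j$ near $\omega_j$. Bump functions of $u$ give nonzero, hence full, elements $e_j$. Apply Proposition 5.2 and let $m\to\infty$.

**The general case.** Let $\Lambda$ be the set of $l$th roots of unity, with $l$ large. Take $\eta$ with $3\eta$ less than their minimal distance, and $\theta\in(0,\pi)$ with $|e^{i\theta}-1|=2\eta$. Apply Lemma 2.1 to each $a_\lambda=(\eta-|u-\lambda|)_+$, with $n=2$ and tolerance $\eta/2$. Put
$$u'=u\exp\Big(i\theta\sum_{\lambda\in\Lambda}k_{\lambda,1}\Big).$$

We claim that no irreducible representation $\pi$ has $\operatorname{sp}\pi(u')\subset\Lambda$. Suppose one does. On the reducing subspace $R_\lambda=\operatorname{ran}\pi(a_\lambda)$, we must have $\pi(u')=\lambda$, so $\pi(u)=\lambda e^{-i\theta\pi(k_{\lambda,1})}$. Since $\|\pi(u)-\lambda\|\le\eta$ there, $\pi(c_{\lambda,1})=0$. Hence $\lambda\notin\operatorname{sp}\pi(u)$. Then $\pi(k_{\lambda,1})$ is invertible on $R_\lambda$, so $R_\lambda=0$. Thus $\pi(u)=\pi(u')$ has spectrum both contained in and disjoint from $\Lambda$, which is absurd.

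Put $\psi(z)=\operatorname{dist}(z,\Lambda)$. By the claim, $(\psi(u')-\gamma)_+$ is full for some $\gamma>0$. Write it as an orthogonal sum $\sum_ia_i$, using one closed arc inside each component of $\mathbb T\setminus\Lambda$. Collapse these arcs to points $\lambda_i$ by functional calculus. This gives $u''$, within $2\pi/l$ of $u'$, with $u''a_i=\lambda_ia_i$.

Apply Lemma 2.1 to each $a_i$ with $n=m$ and a small tolerance, so that every $e_j=\sum_ic_{i,j}$ is full. Choose real $\beta_{ij}$ with $\lambda_ie^{i\beta_{ij}}=\omega_j$, and put $b=\sum\beta_{ij}k_{i,j}$. Then $u''e^{ib}e_j=\omega_je_j$. By Proposition 5.2, the distance from $u$ to the products of two exponentials is at most $2\eta+2\pi/l+3\pi/m$. This is arbitrarily small.

**Failure of $1+\varepsilon$.** Let
$$B=\{x\in C([0,1],M_2):x(0),x(1)\text{ are diagonal}\}.$$
Let $p=e_{11}$, and let $q\in B$ be a projection rotating from $e_{11}$ to $e_{22}$. In $A=C([0,1],B\otimes\mathcal Z)$, consider $u(t)=(2p-1)e^{2\pi itq}$. This lies in $U_0(A)$. Suppose $\|u-e^{ih}\|<1/10$ with $h=h^*$.

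Let $\chi_0,\chi_1:B\otimes\mathcal Z\to\mathcal Z$ take the $(1,1)$ entry at the two endpoints. Put $\lambda=\tau\chi_0-\tau\chi_1$, where $\tau$ is the trace of $\mathcal Z$. This tracial functional vanishes on projections under $p$ or under $1-p$, and $\lambda(q)=1$.

For $t=0,1$, the element $h(t)$ is within $0.11$ of a spectral sum $\pi\sum jP_j$. The projection $\sum_{j\text{ even}}P_j$ is close to $p$, hence unitarily equivalent to it. Thus $|\lambda(h(t))|\le0.22$.

On the other hand, $\chi_s(h(t))-2\pi t\chi_s(q)$ has spectrum within $0.11$ of $2\pi\mathbb Z$ for every $t$. Its trace therefore varies by at most $0.22$. This gives $|\lambda(h(1))-\lambda(h(0))-2\pi|\le0.44$, a contradiction. ∎

## 6. Proof of Theorem C

We combine a dimension obstruction, in the spirit of [P2], with Villadsen's twisting by line bundles [V]. Borel's localization argument for circle actions preserves the obstruction. Cohomology has rational coefficients.

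Let $\gamma$ be a loop of automorphisms of a complex vector bundle $E\to B$, based at the identity. Clutching gives a bundle over $B\times S^2$. Integrating its Chern character over $S^2$ gives
$$s(\gamma)=\sum_rs_r(\gamma),\qquad s_r(\gamma)\in H^{2r}(B).$$
This class is natural, homotopy invariant, and additive under direct sums and products of loops. For a line bundle $L$, $s(\gamma\otimes1_L)=s(\gamma)e^{c_1(L)}$. We orient $S^2$ so that $s(e^{2\pi itp})=\operatorname{ch}(p)$ for a projection $p$.

Suppose $E$ is Hermitian and $B$ is a closed connected manifold. Define the manifold
$$Z_\ell(E)=\{(b,a_1,\dots,a_\ell):a_j\in\operatorname{End}(E_b),\ \|e^{a_1}\cdots e^{a_\ell}-1\|<1\}.$$
The pullback of $E$ to it carries a loop $\Gamma_E$: follow $e^{ta_1}\cdots e^{ta_\ell}$, then return linearly to $1$.

Call $\gamma$ *$\ell$-obstructed* if some $P\in H^{\rm ev}(B)[X_0,X_1,\dots]$ satisfies
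$$P(s(\Gamma_E))=0,\qquad P(s(\gamma))\ne0,$$
where $s_r$ is substituted for $X_r$. Such a loop is not homotopic to any loop $e^{ta_1}\cdots e^{ta_\ell}$, since the $a_j$ would define a section of $Z_\ell(E)\to B$. The property survives pullback to $B\times B'$.

**Lemma 6.1.** *If $E$ has a trivial summand $\mathbb C^2$, then its pullback to $B\times(S^2)^d$ has an $\ell$-obstructed unitary loop supported on that summand, for large $d$.*

*Proof.* Take $2d>\dim Z_\ell(E)$, $P=X_1^d$ and $\gamma(t)=\prod_{j=1}^de^{2\pi itp_j}$, where $p_j$ is the Bott projection of the $j$th sphere. The universal loop is pulled back from $Z_\ell(E)$, so $P$ vanishes on it. But $(\sum_jc_1(p_j))^d\ne0$. ∎

**Lemma 6.2.** *Let $\gamma$ be $\ell$-obstructed on $E$, and let $F\to B$ be a Hermitian bundle. For all large $M$, the loop $\gamma\oplus1$ is $\ell$-obstructed on $E\oplus(F\otimes L)\to B\times\mathbb{CP}^M$, where $L$ is the tautological line bundle.*

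*Proof.* Let $\mathbb T$ act on $Z=Z_\ell(E\oplus F)$ by conjugation by $1\oplus z$. The action is free off the fixed set $Z^{\mathbb T}=Z_\ell(E)\times_BZ_\ell(F)$. Its Borel construction is $Z_\ell(E\oplus(F\otimes L))$ over $B\times\mathbb{CP}^\infty$. Let $\Gamma$ be the universal loop there, and put $t=c_1(L)$.

The restriction map
$$H^j_{\mathbb T}(Z)\to H^j(Z^{\mathbb T}\times\mathbb{CP}^\infty)\tag8$$
is injective for $j>\dim Z$. Indeed, take an invariant tubular neighbourhood $O$ of $Z^{\mathbb T}$. By excision, the relative group is $H^j((Z\setminus Z^{\mathbb T})/\mathbb T,(O\setminus Z^{\mathbb T})/\mathbb T)$, which vanishes in these degrees.

On the fixed set, $s(\Gamma)=s(\Gamma_E)+e^ts(\Gamma_F)$. We separate the two summands by interpolation. Let $P$ witness the obstruction. Choose $R$ such that $2R>\dim Z$ and $P$ involves only $X_0,\dots,X_{R-1}$. For $r<R$, the Chinese remainder theorem gives $\phi_r(y)=\sum_n\phi_{rn}y^n\in\mathbb Q[t^{\pm1}][y]$ with
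$$\phi_r\equiv y^r/r!\pmod{y^R},\qquad\phi_r\equiv0\pmod{(y-t)^R}.$$
Put $\Lambda_r=\sum_nn!\,\phi_{rn}X_n$. If graded classes $\alpha,\beta$ satisfy $\alpha_j=\beta_j=0$ for $j\ge R$, then
$$\Lambda_r(\alpha+e^t\beta)=\sum_{j<R}\big(\phi_r^{(j)}(0)\alpha_j+\phi_r^{(j)}(t)\beta_j\big)=\alpha_r.$$

Choose $c$ so that $P'=t^cP(\Lambda_0,\dots,\Lambda_{R-1})$ has coefficients in $t^RH^{\rm ev}(B)[t]$. On the fixed set, $t$ is not a zero divisor, and $P'(s(\Gamma))$ restricts to $t^cP(s(\Gamma_E))=0$. By (8), $P'(s(\Gamma))=0$. This remains true over $B\times\mathbb{CP}^M$. There, $P'(s(\gamma\oplus1))=t^cP(s(\gamma))$, which is nonzero for $M\ge c$. ∎

**The construction.** Start with $B_1$ a point and $E_1=\mathbb C^2$. Given $E_i\to B_i$, let $A_i$ be the algebra of continuous sections of $\operatorname{End}(E_i)$ over $X_i=B_i\times[0,1]$.

By Lemma 6.1, choose a unitary loop $\gamma_i$ on $E_i$ over $B_i\times(S^2)^{d_i}$ such that $\gamma_i\oplus1$ is $(2i+2)$-obstructed on $E_i^{\oplus i}$. Choose $x_i\in X_i$, and let $F_i$ be the trivial bundle with fibre $(E_i)_{x_i}$. Suppressing pullbacks, put
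$$B_{i+1}=B_i\times(S^2)^{d_i}\times\mathbb{CP}^{M_i},\qquad E_{i+1}=E_i\oplus(F_i\otimes L).$$
By Lemma 6.2, choose $M_i$ so that $\gamma_k\oplus1$ is $(2k+2)$-obstructed on $E_{i+1}^{\oplus k}$ for every $k\le i$. Embed $A_i$ in $A_{i+1}$ by $a\mapsto a\oplus(a(x_i)\otimes1_L)$, and let $A=\varinjlim A_i$.

Choose the $x_i$ so that the images of $\{x_i:i\ge j\}$ are dense in $X_j$ for every $j$. Every nonzero element of $A_j$ then becomes nowhere zero at a later stage, so $A$ is simple. Each point evaluation occupies half the rank. Hence two tracial states on $A_{i+n}$ differ on $A_i$ by at most $2^{1-n}$ in norm, and $A$ has a unique tracial state.

Regard $u_k=\gamma_k\oplus1$ as an element of $U_0(A_{k+1})$, with the interval coordinate as loop parameter. Suppose $u_k\oplus1_{k-1}$ is a limit of products of $k$ exponentials in $M_k(A)$. Then its image $u$ in some $M_k(A_i)$ is exactly a product of $k+1$ exponentials:
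$$u(t)=e^{a_1(t)}\cdots e^{a_{k+1}(t)}.$$
Point evaluations are constant in $t$, so $u(t)u(0)^{-1}=\gamma_k(t)\oplus1$.

Put $g_s(t)=e^{sa_1(t)}\cdots e^{sa_{k+1}(t)}$. The map $(s,t)\mapsto g_s(t)g_s(0)^{-1}$ equals $1$ when $s=0$ or $t=0$. So $\gamma_k\oplus1$ is homotopic to the loop $s\mapsto g_s(1)g_s(0)^{-1}$. That loop has the form $e^{sb_1}\cdots e^{sb_{2k+2}}$, contradicting the obstruction.

Therefore, for $k\ge n$, the unitary $u_k\oplus1_{n-1}$ is not a limit of products of $k$ exponentials in $M_n(A)$. ∎

## References

- **[EHSSTW]** S. Evington, S. Hua, C. Schafhauser, A. Seth, A. Tikuisis, S. White, *Regular simple nuclear C\*-algebras*, arXiv:2610.09390.
- **[ELN]** G. A. Elliott, C. G. Li, Z. Niu, *Classification of reduced free products of nuclear C\*-algebras*, arXiv:2610.36459.
- **[J]** X. Jiang, *Nonstable K-theory for $\mathcal Z$-stable C\*-algebras*, preprint, 1997.
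- **[K]** E. Kirchberg, *The classification of purely infinite C\*-algebras using Kasparov's theory*, unfinished manuscript.
- **[KR]** E. Kirchberg, M. Rørdam, *Non-simple purely infinite C\*-algebras*, Amer. J. Math. 122 (2000).
- **[L1]** H. Lin, *Exponential rank of C\*-algebras with real rank zero and the Brown–Pedersen conjectures*, J. Funct. Anal. 114 (1993).
- **[L2]** H. Lin, *Exponential rank and exponential length for $\mathcal Z$-stable simple C\*-algebras*, arXiv:1301.0356.
- **[LN]** H. Lin, P. W. Ng, *The corona algebra of the stabilized Jiang–Su algebra*, arXiv:1302.4135.
- **[OA]** OpenAI, *A counterexample to Kaplansky's quasitrace conjecture and failure of tensor-product stable finiteness*, preprint, 2026.
- **[P1]** N. C. Phillips, *Reduction of exponential rank in direct limits of C\*-algebras*, Canad. J. Math. 46 (1994).
- **[P2]** N. C. Phillips, *How many exponentials?*, Amer. J. Math. 116 (1994).
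- **[PI]** *Proper infiniteness does not imply $K_1$-injectivity*, arXiv:2612.11305.
- **[STW]** C. Schafhauser, A. Tikuisis, S. White, *Nuclear C\*-algebras: 99 problems*, arXiv:2506.10902 (problem numbering as cited in [EHSSTW]).
- **[Th]** K. Thomsen, *Nonstable K-theory for operator algebras*, K-Theory 4 (1991).
- **[To]** A. S. Toms, *A simple C\*-algebra which is not $K_1$-injective*, arXiv:2609.09535.
- **[V]** J. Villadsen, *On the stable rank of simple C\*-algebras*, J. Amer. Math. Soc. 12 (1999).
- **[W]** W. Winter, *Nuclear dimension and $\mathcal Z$-stability of pure C\*-algebras*, Invent. Math. 187 (2012).
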